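\documentclass[11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{hyp}{Assumption}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rmk}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cc}{\mathsf c}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\ls}{\lesssim}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\erfc}{erfc}

\title[Maxwellian tails for the Landau equation]{Formation of Maxwellian tails for the Landau equation: front location, profile and error estimate}
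\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Landau equation; soft potentials; Maxwellian tails; propagating front}
\subjclass[2020]{35Q20, 35B40, 35B51, 82C40}

\begin{document}

\begin{abstract}
Formal and numerical studies predict that a plasma without fast particles builds its Maxwellian tail behind a front which travels in velocity space and has the shape of the error function. We prove this for the nonlinear homogeneous Landau equation, without smallness or symmetry assumptions. For the Coulomb potential, the ratio of the solution to its Maxwellian converges to $\frac12\erfc(|v|-(6t)^{1/3})$, uniformly in $v\in\R^3$, at the exact rate $t^{-1/3}$. We compute the next term and show that the resulting error $t^{-2/3+\eps}$ has the best possible exponent. Among the soft potentials $-3\le\gamma<0$, a front independent of the initial datum exists if and only if $\gamma\le-1$. The same results hold for inhomogeneous solutions on the torus which relax faster than any power of time.
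\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}\label{sec1}

The Landau equation models charged particles whose velocities change through many small deflections. For a density $f(t,x,v)\ge0$ on $\T^3\times\R^3$ and a force field $E(t,x)$, it reads
\begin{equation}\label{eq:L}
\pa_tf+v\cdot\na_xf+E\cdot\na_vf=\cQ(f,f),\qquad f|_{t=0}=f_0,
\end{equation}
where
\[
\cQ(g,h):=\na\cdot\big((a*g)\na h-(a*\na g)h\big),\qquad a(z):=|z|^{\gamma}\big(|z|^2I-z\otimes z\big).
\]
We consider all soft potentials, and we write $\kappa:=-\gamma\in(0,3]$. The Coulomb potential is $\kappa=3$. Our main concern is the homogeneous equation
\begin{equation}\label{eq:H}
\pa_tf=\cQ(f,f),\qquad \int_{\R^3}f_0\,(1,v,|v|^2)\dd v=(1,0,3),
\end{equation}
whose equilibrium is $\mu(v):=(2\pi)^{-3/2}e^{-|v|^2/2}$.

Convergence to $\mu$ in the usual norms does not tell whether $f$ is comparable to $\mu$ at speeds where both are very small. Yet these speeds govern processes with an energy threshold, such as ionization or fusion. The aim of this paper is to describe the ratio $f/\mu$ for large times, uniformly in the velocity.

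\subsection{Earlier work on Maxwellian tails}\label{sec11}

The slow filling of the tail was observed by MacDonald, Rosenbluth and Chuck \cite{MRC} in 1957. For isotropic solutions and power-law potentials, Potapenko, Bobylev, de Azevedo and de Assis \cite{PBAA} derived a formal asymptotic solution: $f/\mu$ is a wave that moves to high speeds and is given by the error function. They confirmed it numerically. Chavanis and Lemou \cite{CL} extended the formal analysis to a class of linear Fokker--Planck equations. Bobylev, Gamba and Potapenko \cite{BGP} returned to the Landau equation, and presented this asymptotic solution as the description of tail formation for a wide class of data concentrated at thermal speeds. The location of the front and its leading profile in our theorems are therefore predictions of these works. To our knowledge they have not been proved for the nonlinear equation, even for radial data close to equilibrium.

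On the rigorous side, Guillen and Silvestre \cite{GS} proved that \eqref{eq:H} has global smooth solutions. Rates of convergence in entropy or in weighted norms are given in \cite{TV,Ca,CDH}, and on the torus in \cite{DV,SG}. Filbet, Gui and He \cite{FGH} obtained weighted Sobolev bounds that are uniform in time. Concerning the tails, Gaussian upper bounds are proved by barriers in \cite{CSS,GS}, and Bobylev \cite{Bo} propagated exponential moments of order three for radial Coulomb solutions. Recently Feng and Wang \cite{FW} proved, for the Coulomb potential and data with two-sided Gaussian bounds, that $ce^{-C|v|^2}\le f\le Ce^{-c|v|^2}$ for all times. The exponents in such bounds are not that of $\mu$, so they neither bound $f/\mu$ nor locate the front.

\subsection{Notation and assumptions}\label{sec12}

We write $\br v:=(1+|v|^2)^{1/2}$, $r:=|v|$, $\|g\|_{L^p_m}:=\|\br v^mg\|_{L^p}$, and $\na:=\na_v$. The standard normal distribution function is $\Phi$, so that $\frac12\erfc(y)=\Phi(-\sqrt2\,y)$. A quantity is $O(t^{-\infty})$ if it is $O(t^{-N})$ as $t\to\infty$ for every $N$. The notation $A\ls B$ means $A\le CB$. Constants may depend on $\kappa$, on the solution and on auxiliary exponents, but never on $(t,x,v)$.

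\begin{hyp}[Thin initial tails]\label{hyp1}
The datum $f_0$ is continuous, and $0\le f_0\le C_0e^{-b|v|^2}$ for some $C_0>0$ and $b>1/2$.
\end{hyp}

This covers all continuous compactly supported data. The value $b=1/2$ must be excluded, as $f=\mu$ shows.

\begin{hyp}[Rapid relaxation]\label{hyp2}
The function $f\ge0$ solves \eqref{eq:L}. It is continuous for $t\ge0$, and of class $C^1$ in $(t,x)$ and $C^2$ in $v$ for $t>0$. The quantity
\[
\delta(t):=\sup_{x}\Big(\|f(t,x,\cdot)-\mu\|_{L^\infty_8}+|E(t,x)|\Big)
\]
is bounded on $[0,\infty)$ and is $O(t^{-\infty})$.
\end{hyp}

For inhomogeneous solutions this is a genuine hypothesis. Decay of this kind is known near equilibrium \cite{SG}, and under a priori smoothness and lower bounds \cite{DV}. For homogeneous solutions it always holds.

\begin{prop}\label{prop:relax}
Let $0<\kappa\le3$, and let $f_0$ satisfy Assumption \ref{hyp1} and the normalization in \eqref{eq:H}. Then the global classical solution of \eqref{eq:H} satisfies Assumption \ref{hyp2}.
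\end{prop}

For $\kappa=3$ and smooth data, this follows from \cite{CDH} and \cite[Proposition 1.1]{FGH}. The proof in Section \ref{sec22} follows the scheme of these two papers and covers every $\kappa$.

\subsection{Main results}\label{sec13}

\subsubsection*{A bound by the equilibrium itself}
We set $\vartheta:=\min(\kappa,1)$ and $\alpha:=1+2/\vartheta$.

\begin{thm}\label{thm:bound}
Under Assumptions \ref{hyp1} and \ref{hyp2}, there exist $K,k_0>0$ such that
\begin{equation}\label{eq:upper}
f(t,x,v)\le K\,\mu(v)\exp\Big(-\frac{k_0|v|^2}{(1+t)^{\alpha}}\Big)\qquad\text{for all }(t,x,v).
\end{equation}
Moreover,
\begin{equation}\label{eq:bulk}
\sup_{x,\ |v|\le t^{1/8}}\Big|\frac f\mu-1\Big|=O(t^{-\infty}).
\end{equation}
\end{thm}

\subsubsection*{The front}
The front will be located at the speed $R(t)$, and it will need a time of order $\sigma(t)$ to pass a given speed, where
\[
R(t):=(2\kappa t)^{1/\kappa},\qquad
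\sigma(t):=\begin{cases}t^{1-1/\kappa},&1<\kappa\le3,\\ (\log t)^{1/2},&\kappa=1,\\ 1,&0<\kappa<1.\end{cases}
\]
With $y:=|v|-R(t)$ and $\nu:=\kappa-1$, we define the profile
\begin{equation}\label{eq:F}
F(t,v):=\begin{cases}
\Phi\big(-y/\sqrt{2\log R(t)}\big),&\kappa=1,\\[0.3em]
\Phi(-\sqrt\nu\,y),&1<\kappa\le2,\\[0.3em]
\Phi(-\sqrt\nu\,y)-\dfrac{p_0+p_2y^2}{R(t)}\,\sqrt\nu\,\Phi'(\sqrt\nu\,y),&2<\kappa\le3,
\end{cases}
\end{equation}
where
\begin{equation}\label{eq:const}
\beta:=\frac{4+\kappa-\kappa^2}2,\qquad p_2:=\frac{\kappa\nu}{2(3\nu-1)},\qquad p_0:=\frac{\beta+2p_2}{\nu-1}.
\end{equation}

\begin{thm}\label{thm:front}
Let $1\le\kappa\le3$. Under Assumptions \ref{hyp1} and \ref{hyp2}, for every $\eps>0$ and all large $t$,
\[
\sup_{x\in\T^3,\ v\in\R^3}\Big|\frac{f(t,x,v)}{\mu(v)}-F(t,v)\Big|\le C_\eps\,\sigma(t)^{-1+\eps}.
\]
\end{thm}

The next theorem locates the front for the remaining potentials. It also shows that the range of $\kappa$ and the exponent $-1$ above cannot be improved. Let $T(r):=r^\kappa/(2\kappa)$ be the inverse function of $R$.

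\begin{thm}\label{thm:sharp}
Suppose that Assumptions \ref{hyp1} and \ref{hyp2} hold.
\begin{itemize}
\item[(i)] If $0<\kappa<1$, then
\[
\lim_{X\to\infty}\ \limsup_{t\to\infty}\ \sup_{x,\ |t-T(|v|)|\ge X}\Big|\frac f\mu-\mathbf 1_{\{T(|v|)<t\}}\Big|=0.
\]
\item[(ii)] For every $0<\kappa\le3$, we have
\[
\limsup_{t\to\infty}\ \sigma(t)\sup_{x,v}\frac{|f(t+1,x,v)-f(t,x,v)|}{\mu(v)}>0.
\]
\end{itemize}
\end{thm}

By \eqref{eq:upper}, the solution $f(\cdot+1)$ satisfies the same assumptions as $f$. Hence (ii) implies that no single function of $(t,v)$ approximates $f/\mu$ uniformly, with error $o(1/\sigma)$, for all admissible data. In particular, \emph{a front independent of the datum exists if and only if $\gamma\le-1$}. For $\gamma>-1$ we do not address the convergence to a profile that depends on the datum.

Combining these statements, we obtain the following result in the physical case.

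\begin{thm}\label{thm:coulomb}
Let $f$ solve \eqref{eq:H} with $\gamma=-3$, where $f_0$ satisfies Assumption \ref{hyp1}. Put $R=(6t)^{1/3}$ and $y=|v|-R$. Then for every $\eps>0$, uniformly in $v\in\R^3$,
\begin{equation}\label{eq:coulomb}
\frac{f(t,v)}{\mu(v)}=\frac12\erfc(y)-\frac{(1+3y^2)\,e^{-y^2}}{5\sqrt\pi\,R}+O(t^{-2/3+\eps}).
\end{equation}
The moments of $f$ satisfy
\begin{equation}\label{eq:moments}
\lim_{t\to\infty}\ \sup_{p\ge0}\left|\frac{\int|v|^pf(t,v)\dd v}{\int|v|^p\mu(v)\dd v}-\Phi\big((6t)^{1/3}-\sqrt p\,\big)\right|=0.
\end{equation}
\end{thm}

\begin{proof}
For $\kappa=3$ we have $\nu=2$, $\beta=-1$, $p_2=3/5$ and $p_0=1/5$. Thus \eqref{eq:coulomb} follows from Proposition \ref{prop:relax} and Theorem \ref{thm:front}.

Let $V_p$ have density proportional to $|v|^p\mu$, and let $G$ be an independent standard normal variable. By \eqref{eq:coulomb}, the quotient in \eqref{eq:moments} equals $\mathbb P(|V_p|+G/\sqrt2\le R)+o(1)$, uniformly in $p$. The variable $|V_p|$ has a $\chi$ distribution with $p+3$ degrees of freedom, so $|V_p|-\sqrt p$ converges in law to $\mathcal N(0,1/2)$ as $p\to\infty$. The above probability therefore differs from $\Phi(R-\sqrt p)$ by a quantity that tends to $0$ as $p\to\infty$, uniformly in $R$. For bounded $p$, both terms tend to $1$ as $t\to\infty$.
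\end{proof}

Thus the plain error function is accurate to the exact order $t^{-1/3}$. The moment of large order $p$ reaches its equilibrium value abruptly, at time $p^{3/2}/6$, within a window of order $p$.

The proof has two main ingredients. The first is a Gaussian barrier whose temperature tends to that of $\mu$ at a polynomial rate. It costs only powers of $t$, which the rapid relaxation absorbs. As a result, $f/\mu$ solves a linear parabolic equation without zeroth-order term, up to an error that is $O(t^{-\infty})$ in the uniform norm. The second is a pair of barriers obtained by running an explicit approximate front slightly faster and slightly slower than real time. This adapts the shifted waves of Fife and McLeod \cite{FM}.

Section \ref{sec2} contains estimates on the collision operator and the proof of Proposition \ref{prop:relax}. Theorem \ref{thm:bound} is proved in Section \ref{sec3}, and Theorems \ref{thm:front} and \ref{thm:sharp} in Section \ref{sec4}. The appendices contain the quoted results and two lemmas on moments and entropy.

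\section{Analytic results on the collision operator}\label{sec2}

\subsection{Preliminary results}\label{sec21}

We use the nondivergence form
\[
\cQ(g,h)=A[g]:\na^2h+\cc[g]\,h,\qquad A[g]:=a*g,
\]
where $\cc[g]:=2(3-\kappa)|\cdot|^{-\kappa}*g$ if $\kappa<3$, and $\cc[g]:=8\pi g$ if $\kappa=3$. For a Gaussian $G=e^{-q|v|^2}$ this gives
\begin{equation}\label{eq:QG}
\cQ(g,G)/G=4q^2A[g]v\cdot v-2q\tr A[g]+\cc[g].
\end{equation}
Since $\cQ(\mu,\mu)=0$, we have in particular
\begin{equation}\label{eq:id}
\tr A[\mu]=A[\mu]v\cdot v+\cc[\mu].
\end{equation}

\begin{lem}\label{lem:coef}
For $g\in L^\infty_8$, we have
\[
|A[g]|+|A[g]v\cdot v|\ls\|g\|_{L^\infty_8}\br v^{2-\vartheta},\qquad |\cc[g]|\ls\|g\|_{L^\infty_8}.
\]
\end{lem}

\begin{proof}
Since $a(z)z=0$, we have $a(v-w)v\cdot v=a(v-w)w\cdot w\le|v-w|^{2-\kappa}|w|^2$. The first bound then follows from $\int|v-w|^{2-\kappa}\br w^{-6}\dd w\ls\br v^{(2-\kappa)_+}$. The second is immediate.
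\end{proof}

The ratio $f/\mu$ will be compared with solutions of $\pa_tu=Lu$, where
\[
Lu:=A[\mu]:\na^2u-2A[\mu]v\cdot\na u.
\]

\begin{lem}\label{lem:L}
On radial functions, $Lu=\ell(r)u''+d(r)u'$. As $r\to\infty$, with $\beta$ as in \eqref{eq:const},
\begin{equation}\label{eq:ld}
\ell(r)=2r^{-\kappa}\big(1+O(r^{-2})\big),\qquad d(r)=-2r^{1-\kappa}\big(1-\beta r^{-2}+O(r^{-3})\big).
\end{equation}
Moreover, $\br v^{-3}I\ls A[\mu]\ls\br v^2I$ and $|\na A[\mu]|\ls\br v^2$.
\end{lem}

\begin{proof}
By rotational symmetry, $A[\mu]$ has the eigenvector $v$, with an eigenvalue $\ell(r)$, and a double eigenvalue on $v^\perp$. Hence $L$ has the stated form, with $d=(\tr A[\mu]-\ell)/r-2r\ell$. For $v=re_1$,
\[
\ell=\int|v-w|^{-\kappa}(w_2^2+w_3^2)\mu(w)\dd w,\qquad \tr A[\mu]=2\int|v-w|^{2-\kappa}\mu(w)\dd w.
\]
The region $|w|>r/2$ contributes $O(r^{-\infty})$. In the remaining region we use
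\[
|v-w|^p=r^p\Big(1-\frac{pw_1}r+\frac{p\,(|w|^2+(p-2)w_1^2)}{2r^2}+O\big(|w|^3r^{-3}\big)\Big).
\]
Computing the Gaussian moments, we find
\[
\ell=2r^{-\kappa}\Big(1-\frac{\kappa(3-\kappa)}{2r^2}+O(r^{-3})\Big),\quad
\tr A[\mu]=2r^{2-\kappa}\Big(1+\frac{(2-\kappa)(3-\kappa)}{2r^2}+O(r^{-3})\Big).
\]
Thus $d=-2r^{1-\kappa}+(4+\kappa-\kappa^2)r^{-1-\kappa}+O(r^{-2-\kappa})$, which is \eqref{eq:ld}. The lower bound on $A[\mu]$ follows from these expansions, since $A[\mu]$ is continuous and positive definite. The upper bounds follow from Lemma \ref{lem:coef} applied to $\mu$ and $\na\mu$.
\end{proof}

We shall use the weak maximum principle in the following form. Suppose that
\[
\pa_tw+v\cdot\na_xw+B\cdot\na w-A:\na^2w-cw\le0,
\]
where $A\ge0$ and $c$ is bounded above. If $w\le0$ initially, and $\limsup_{|v|\to\infty}w\le0$ uniformly in $x$ and locally uniformly in $t$, then $w\le0$. Indeed, a positive maximum of $e^{-Ct}w$ on a bounded time interval would be attained, which is impossible for $C>\sup c$. No growth condition on $A$ or $B$ is needed. The same argument applies in bounded domains.

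\subsection{Proof of Proposition \ref{prop:relax}}\label{sec22}

Let $g:=f-\mu$ and $M_m(t):=\|f(t)\|_{L^1_m}$. We denote by $\cH(t):=\int f\log(f/\mu)\dd v$ the relative entropy, and by $\cD:=-\cH'$ its dissipation. By Theorem \ref{thm:known}-(1), $\delta$ is bounded on bounded intervals. The same theorem and the Sobolev inequality for $\sqrt f$ give
\begin{equation}\label{eq:L3}
\sup_{t\ge1}\|f(t)\|_{L^3}<\infty.
\end{equation}

\subsubsection*{Decay in integral norms}
Lemma \ref{lem:mom} gives $M_m(t)\ls_mt$ for $t\ge1$. In particular $M_7\le M_{56}^{1/8}\ls t^{1/8}$. We apply Lemma \ref{lem:ent} with $\rho=t^{1/12}$. The integral over $\{\br v\ge\rho\}$ in that lemma is $O(t^{-\infty})$. This follows from the moment bounds, \eqref{eq:L3} and the inequality $\int_\Omega f^{3/2}\le(\int_\Omega f)^{3/4}\|f\|_{L^3}^{3/4}$. Therefore
\[
\cH'\le-c\,t^{-1/2}\,\cH+O(t^{-\infty}),
\]
and integration over $[t/2,t]$ gives $\cH=O(t^{-\infty})$. By Pinsker's inequality and $\|g\|_{L^1_m}^2\le\|g\|_{L^1}\|g\|_{L^1_{2m}}$, we get $\|g\|_{L^1_m}=O(t^{-\infty})$ for every $m$.

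All moments are thus bounded uniformly in time. By \eqref{eq:L3}, so are all the norms $\|f(t)\|_{L^2_m}$ for $t\ge1$. As in \cite{FGH}, we now apply a smoothing estimate on sliding time windows. Theorem \ref{thm:known}-(2) on $[t-1,t]$ shows that $f$ is bounded on $[0,\infty)\times\R^3$. Consequently $\|g\|_{L^4}=O(t^{-\infty})$.

Splitting the convolutions at $|z|=1$, we obtain $\cc[f]\ls1$, $A[f]v\cdot v\ls\br v^2$, and
\begin{equation}\label{eq:Ag}
|A[g]|\ls\br v^2\big(\|g\|_{L^1_2}+\|g\|_{L^4}\big)=\br v^2\,O(t^{-\infty}).
\end{equation}
In the same way $\|\cc[g]\mu\|_{L^4}\ls\|g\|_{L^1}+\|g\|_{L^4}$. Hence
\begin{equation}\label{eq:g}
\pa_tg-A[f]:\na^2g=S:=\cc[f]g+\cQ(g,\mu),\qquad \|S(t)\|_{L^4}=O(t^{-\infty}).
\end{equation}

\subsubsection*{The region $|v|\ge t^2$}
By \eqref{eq:QG}, the function $G=C_0\exp\big(C_1t-b|v|^2/(1+C_2t)\big)$ satisfies $\pa_tG\ge\cQ(f,G)$ when $C_1$ and $C_2$ are large. Thus $f\le G$. For large $t$ and $|v|\ge t^2$ this gives $f\ls e^{-|v|}$, and hence $\br v^8|g|=O(t^{-\infty})$.

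\subsubsection*{The region $|v|\le t^2$}
Fix a large $t_0$ and a point $|v_0|\le t_0^2$. Put $B:=A[\mu](v_0)^{1/2}$ and $\rho:=t_0^{-20}$. By Lemma \ref{lem:L}, $|B|\ls t_0^2$ and $|B^{-1}|\ls t_0^3$. On $Q_1:=(-1,0]\times\{|\zeta|<1\}$, the function $\tilde g(s,\zeta):=g(t_0+\rho^2s,v_0+\rho B\zeta)$ solves
\[
\pa_s\tilde g-\tilde A:\na_\zeta^2\tilde g=\rho^2\tilde S,\qquad \tilde A:=B^{-1}A[f]B^{-1},
\]
where $\tilde S$ is the rescaled source. Lemma \ref{lem:L} and \eqref{eq:Ag} give $|\tilde A-I|\ls t_0^{-8}$. We may thus apply Theorem \ref{thm:known}-(3). The inverse Jacobian of the change of variables is bounded by a power of $t_0$, so
\[
|g(t_0,v_0)|\ls t_0^{C}\sup_{t_0-1\le t\le t_0}\big(\|g(t)\|_{L^4}+\|S(t)\|_{L^4}\big)=O(t_0^{-\infty}).
\]
Since $\br{v_0}^8\ls t_0^{16}$, the proof is complete. \qed

\section{Proof of Theorem \ref{thm:bound}: Analysis of the ratio $f/\mu$}\label{sec3}

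From now on, Assumptions \ref{hyp1} and \ref{hyp2} are in force. We write $g:=f-\mu$ and $h:=f/\mu$.

\subsection{The upper bound}\label{sec31}

Set
\[
k_0:=\min(b-\tfrac12,\tfrac12),\qquad k(t):=k_0(1+t)^{-\alpha},\qquad G:=\exp\big(\Lambda(t)-(\tfrac12+k(t))|v|^2\big),
\]
with $\Lambda(0)=\log C_0$, so that $f_0\le G(0)$. The identity \eqref{eq:id} cancels the terms of order one in \eqref{eq:QG}:
\[
\cQ(\mu,G)/G=2k(1+2k)A[\mu]v\cdot v-2k\,\cc[\mu]\le Ck\br v^{2-\vartheta}.
\]
By Lemma \ref{lem:coef} and Assumption \ref{hyp2},
\[
\big(|\cQ(g,G)|+|E\cdot\na G|\big)/G\ls\delta\br v^{2-\vartheta}\ls k\br v^{2-\vartheta}.
\]
It follows that
\[
\frac{\pa_tG+E\cdot\na G-\cQ(f,G)}G\ge\Lambda'+k\Big(\frac{\alpha|v|^2}{1+t}-C_1\br v^{2-\vartheta}\Big)\ge\Lambda'-C_2\,k\,(1+t)^{2/\vartheta-1},
\]
where we used Young's inequality. By the choice of $\alpha$, the last term equals $C_2k_0(1+t)^{-2}$. We take $\Lambda'$ equal to it. Then $\Lambda$ is bounded and $G$ is a supersolution. Since $\cc[f]$ is bounded and $f$ tends to zero uniformly as $|v|\to\infty$, the maximum principle gives $f\le G$. This proves \eqref{eq:upper}.

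\subsection{Reformulation of the equation}\label{sec32}

We introduce the linear operator
\[
\cP u:=\pa_tu+v\cdot\na_xu+E\cdot\na u-A[f]:\na^2u+2A[f]v\cdot\na u.
\]
It has no term of order zero.

\begin{lem}\label{lem:P}
We have $\sup_{x,v}|\cP h|=O(t^{-\infty})$. Furthermore, for every smooth function $u(t,v)$,
\begin{equation}\label{eq:PL}
|\cP u-(\pa_t-L)u|\ls\delta(t)\br v^3\big(|\na u|+|\na^2u|\big).
\end{equation}
\end{lem}

\begin{proof}
Substituting $f=\mu h$ in \eqref{eq:L} and using $\cQ(f,\mu)=\cQ(g,\mu)$, we obtain
\[
\cP h=\big(\cQ(g,\mu)/\mu+E\cdot v\big)h.
\]
By \eqref{eq:QG}, Lemma \ref{lem:coef} and \eqref{eq:upper}, the right-hand side is bounded by
\[
C\delta\br v^2e^{-k(t)|v|^2}\ls\delta(t)/k(t)=O(t^{-\infty}).
\]
The estimate \eqref{eq:PL} follows from $A[f]=A[\mu]+A[g]$ and Lemma \ref{lem:coef}.
\end{proof}

\subsection{Convergence on a growing ball}\label{sec33}

Fix $p\ge2$ and let $\psi:=r^pt^{-p/4}$. By \eqref{eq:ld}, there exists $r_p\ge1$ such that $L\psi\le-pr^{-\kappa}\psi$ for $r\ge r_p$. Consider the domain
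\[
\Omega:=\{t\ge t_p,\ x\in\T^3,\ r_p\le r\le t^{1/4}\}.
\]
There we have $r^{-\kappa}\ge t^{-3/4}$. If $t_p>r_p^4$ is large enough, \eqref{eq:PL} gives
\[
\cP\psi\ge\Big(p\,t^{-3/4}-\frac p{4t}-C_p\,\delta(t)\,t^{1/2}\Big)\psi\ge t^{-(p+3)/4}\qquad\text{in }\Omega.
\]
By Lemma \ref{lem:P}, we thus have $|\cP(h-1)|\ls\cP\psi$ in $\Omega$.

On the parabolic boundary of $\Omega$ we have $|h-1|\ls\psi$. Indeed, $h$ is bounded, and $\psi$ is bounded below on $\{t=t_p\}$ and on $\{r=t^{1/4}\}$. For $r\le r_p$ we have $|h-1|\ls\delta(t)\ls t^{-p/4}$.

The maximum principle gives $|h-1|\ls\psi$ in $\Omega$. Therefore $|h-1|\ls t^{-p/8}$ for $r\le t^{1/8}$. Since $p$ is arbitrary, \eqref{eq:bulk} follows. \qed

\section{Proof of Theorems \ref{thm:front} and \ref{thm:sharp}: Analysis of the front}\label{sec4}

For $\kappa<1$, we extend the definition \eqref{eq:F} by $F(t,v):=\Phi(t-T(|v|))$. In that range $F$ only serves to build barriers.

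\subsection{An approximate solution}\label{sec41}

The point of the next lemma is that the residual is small compared with the time derivative. It can therefore be absorbed by a change of time.

\begin{lem}\label{lem:U}
There exist $t_*>1$, a smooth function $U(t,v)$ defined for $t\ge t_*$, and a smooth function $\lambda:[t_*,\infty)\to(0,1/2]$, such that, uniformly in $v$:
\begin{itemize}
\item[(a)] $0\le U\le1$, $U=1$ for $r\le R(t)/2$, $U=0$ for $r\ge2R(t)$, and $U-F=O(t^{-\infty})$;
\item[(b)] $|\na U|+|\na^2U|\ls1$ and $|\pa_tU|\ls1/\sigma(t)$;
\item[(c)] $|\pa_tU-LU|\le\lambda(t)\,\pa_tU+O(t^{-\infty})$;
\item[(d)] $\Theta(t):=\int_{t_*}^t\lambda\ls_\eps\sigma(t)^\eps$ for every $\eps>0$.
\end{itemize}
\end{lem}

\begin{proof}
Let $Y:=(\log t)^2$. Set $z:=R(t)-r$ if $\kappa\ge1$, and $z:=t-T(r)$ if $\kappa<1$. Choose a smooth function $0\le\chi\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$, and define
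\[
U:=\chi(z/Y)\,F+\big(1-\chi(z/Y)\big)\mathbf 1_{\{z>0\}}.
\]
For $|z|\le2Y$ we have $r/R(t)\to1$ as $t\to\infty$. In this region $0\le F\le1$ for large $t$. When $\kappa>2$, this is because $\min(\Phi(\zeta),1-\Phi(\zeta))\gtrsim\Phi'(\zeta)/\br\zeta$ and $Y^3=o(R)$.

For $|z|\ge Y$, the function $F-\mathbf 1_{\{z>0\}}$ is $O(t^{-\infty})$. So are its first and second derivatives for $Y\le|z|\le2Y$. For $\kappa=1$, note that $Y^2/\log R\sim(\log t)^3$. This proves (a), and also (b) and (c) for $|z|\ge Y$. It remains to treat the region $|z|\le Y$, where $U=F$. There the bounds on $\na U$ and $\na^2U$ are immediate.

\smallskip
\emph{The case $\kappa\ge1$.} We use the variables $R$ and $y=r-R$, and recall that $R'=2R^{1-\kappa}$. For a function $u(R,y)$,
\[
\frac{(\pa_t-L)u}{R'}=\pa_Ru-\frac{\ell}{R'}\,u_{yy}-\Big(1+\frac d{R'}\Big)u_y.
\]
By \eqref{eq:ld}, for $|y|\le Y$,
\[
\frac\ell{R'}=\frac1R-\frac{\kappa y}{R^2}+O\Big(\frac{\br y^2}{R^3}\Big),\qquad
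1+\frac d{R'}=\frac{\nu y}R+\frac{\beta-\kappa\nu y^2/2}{R^2}+O\Big(\frac{\br y^3}{R^3}\Big).
\]
Consequently,
\begin{equation}\label{eq:exp}
\frac{(\pa_t-L)u}{R'}=\pa_Ru-\frac{\cA u}R-\frac{\cB u}{R^2}+O\Big(\frac{\br y^3}{R^3}\big(|u_y|+|u_{yy}|\big)\Big),
\end{equation}
where
\[
\cA:=\pa_y^2+\nu y\,\pa_y,\qquad \cB:=-\kappa y\,\pa_y^2+\big(\beta-\tfrac12\kappa\nu y^2\big)\pa_y.
\]

If $\kappa=1$, then $\cA=\pa_y^2$, and $F$ solves $\pa_RF=R^{-1}F_{yy}$ exactly. Moreover $|F_{yy}|\le|y||F_y|$. Hence
\[
|(\pa_t-L)F|\ls Y^CR^{-2}R'|F_y|,\qquad \pa_tF=(1+o(1))R'|F_y|.
\]

If $\kappa>1$, let $u_0(y):=\Phi(-\sqrt\nu\,y)$. Then $u_0''=-\nu yu_0'$, so that
\[
\cA u_0=0,\qquad \cB u_0=\big(\beta+\tfrac12\kappa\nu y^2\big)u_0'.
\]
For $1<\kappa\le2$ we have $F=u_0$, and \eqref{eq:exp} gives
\[
|(\pa_t-L)F|\ls Y^CR^{-2}R'|u_0'|,\qquad \pa_tF=R'|u_0'|.
\]
For $2<\kappa\le3$ we have $F=u_0+u_1/R$, where $u_1=Pu_0'$ and $P=p_0+p_2y^2$. A direct computation and \eqref{eq:const} give
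\[
(\cA+1)u_1=\big(P''-\nu yP'+(1-\nu)P\big)u_0'=\big(2p_2+(1-\nu)p_0+(1-3\nu)p_2y^2\big)u_0'=-\cB u_0.
\]
The terms of order $R^{-2}$ in \eqref{eq:exp} therefore cancel, and
\[
|(\pa_t-L)F|\ls Y^CR^{-3}R'|u_0'|,\qquad \pa_tF=(1+o(1))R'|u_0'|.
\]

In all three cases $0<\pa_tF\ls1/\sigma$. Property (c) holds with $\lambda=CY^CR^{-2}$ if $\kappa\le2$, and with $\lambda=CY^CR^{-3}$ if $\kappa>2$. Thus $\lambda\ls(\log t)^C/t$ for $\kappa>1$, while $\lambda$ is integrable for $\kappa=1$. This gives (d).

\smallskip
\emph{The case $\kappa<1$.} By \eqref{eq:ld}, we have $LT=-1+O(r^{-2})$ and $\ell\,(T')^2=O(r^{\kappa-2})$. Hence, for $|z|\le Y$,
\[
|(\pa_t-L)F|=\big|(1+LT)\Phi'(z)-\ell\,(T')^2\,\Phi''(z)\big|\ls YR^{\kappa-2}\,\Phi'(z),\qquad \pa_tF=\Phi'(z).
\]
We take $\lambda=CYt^{1-2/\kappa}$, which is integrable because $\kappa<1$. In every case $\lambda\le1/2$ once $t_*$ is large.
\end{proof}

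\subsection{Comparison with two fronts}\label{sec42}

Let $m:=3(\alpha+1)$. For a large starting time $s$, we define $\tau_\pm$ on $[s,\infty)$ by
\[
\tau_\pm'=1\pm\lambda(\tau_\pm),\qquad \tau_-(s)=s^{\kappa/9},\qquad \tau_+(s)=s^m.
\]
Since $1/2\le\tau_\pm'\le3/2$, we have
\begin{equation}\label{eq:tau}
s^{\kappa/9}+\frac{t-s}2\le\tau_\pm(t)\le s^m+2t,\qquad |\tau_\pm(t)-t|\le s^m+2\Theta(s^m+2t).
\end{equation}
We put $W_\pm(t,v):=U(\tau_\pm(t),v)$.

\begin{prop}\label{prop:trap}
Let $K$ be as in \eqref{eq:upper}. For every $N$ there exists $C_N$, independent of $s$, such that for all large $s$ and all $t\ge s$,
\begin{equation}\label{eq:trap}
W_--C_Ns^{-N}\le h\le W_++K(W_+-W_-)+C_Ns^{-N}.
\end{equation}
\end{prop}

\begin{proof}
All bounds in this proof are uniform in $s$. We have
\[
(\pa_t-L)W_\pm=\big[(\pa_tU-LU)\pm\lambda\,\pa_tU\big](\tau_\pm(t),v).
\]
Lemma \ref{lem:U}-(c) therefore gives $\pm(\pa_t-L)W_\pm\ge-C_N\tau_\pm^{-N}$. The derivatives of $W_\pm$ in $v$ are bounded and supported in $\{r\le2R(3t^m)\}$. Hence the right-hand side of \eqref{eq:PL} for $u=W_\pm$ is $O(t^{-\infty})$. By Lemma \ref{lem:P} and the lower bound in \eqref{eq:tau}, there is a function $\eta(t)\ge0$ such that
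\[
\cP W_+\ge-\eta,\qquad \cP W_-\le\eta,\qquad |\cP h|\le\eta,\qquad \int_s^\infty\eta\dd t=O(s^{-\infty}).
\]
In particular, $W:=(1+K)W_+-KW_-$ satisfies $\cP W\ge-(1+2K)\eta$.

We next compare these functions at time $s$. For large $s$ we have $2R(\tau_-(s))\le s^{1/8}$ and $R(\tau_+(s))\ge2s^\alpha$. We distinguish three regions.
\begin{itemize}
\item If $r\le s^{1/8}$, then $W_-\le1=W_+\le W$, while $h=1+O(s^{-\infty})$ by \eqref{eq:bulk}.
\item If $s^{1/8}\le r\le s^\alpha$, then $W_-=0\le h\le K<1+K=W$.
\item If $r\ge s^\alpha$, then $W_-=0$ and $W\ge0$, while $0\le h=O(s^{-\infty})$ by \eqref{eq:upper}.
\end{itemize}
Thus $W_--\eta_0\le h\le W+\eta_0$ at time $s$, with $0\le\eta_0=O(s^{-\infty})$.

The functions $h$ and $W_\pm$ tend to zero as $|v|\to\infty$, uniformly in $x$ and locally uniformly in $t$. We may therefore apply the maximum principle for $\cP$ to
\[
h-W-\eta_0-(2+2K)\int_s^t\eta\qquad\text{and}\qquad W_--h-\eta_0-2\int_s^t\eta.
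\]
Both functions are nonpositive, which proves \eqref{eq:trap}.
\end{proof}

\begin{rmk}
The ratio $h$ may exceed $1$ in the transition region at time $s$. The term $K(W_+-W_-)$ accounts for this overshoot. It becomes small when the lag between the two fronts is small compared with $\sigma(t)$.
\end{rmk}

\subsection{Error estimates}\label{sec43}

\begin{proof}[Proof of Theorem \ref{thm:front}]
We may assume that $\eps<1/2$. Since $\kappa\ge1$, we have $\sigma(t)\to\infty$. Given a large time $t$, we apply Proposition \ref{prop:trap} with
\[
s:=\sigma(t)^{\eps/m}\le t,\qquad N\ge m/\eps.
\]
Then $s^{-N}\le1/\sigma(t)$. By \eqref{eq:tau} and Lemma \ref{lem:U}-(d), $|\tau_\pm(t)-t|\ls\sigma(t)^\eps=o(t)$. Lemma \ref{lem:U}-(b) now gives
\[
|W_\pm(t,v)-U(t,v)|\ls\sigma(t)^{-1+\eps}.
\]
Inserting this in \eqref{eq:trap} and using $U-F=O(t^{-\infty})$, we obtain the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
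(i) Here $\Theta$ is bounded. Fix a large $s$. By \eqref{eq:tau}, we have $|\tau_\pm(t)-t|\le X_s$ for all $t\ge s$, where $X_s:=s^m+2\sup\Theta$. As $t\to\infty$, we have $W_\pm=\Phi(\tau_\pm(t)-T(r))+o(1)$ uniformly in $v$. If $|t-T(r)|\ge X$, then \eqref{eq:trap} with $N=1$ gives
\[
\big|h-\mathbf 1_{\{T(r)<t\}}\big|\le(1+K)\,\Phi(X_s-X)+C_1s^{-1}+o(1).
\]
We let $t\to\infty$, then $X\to\infty$, and finally $s\to\infty$.

(ii) Take $|v|=R(t)$ and $n:=\lceil X\sigma(t)\rceil$. We claim that, for $X$ fixed and large enough,
\[
h(t+n,x,v)-h(t-n,x,v)\ge\tfrac12\qquad\text{for all large }t.
\]
For $\kappa<1$ this follows from (i), since $T(|v|)=t$. For $\kappa\ge1$, we have $R(t\pm n)-R(t)=\pm(1+o(1))\,nR'(t)$. Moreover $\sigma R'$ is comparable to $1$ if $\kappa>1$, and to $\sqrt{\log R}$ if $\kappa=1$. The claim then follows from Theorem \ref{thm:front} and \eqref{eq:F}.

At least one of the $2n$ unit increments of $h$ between the times $t-n$ and $t+n$ is therefore at least $1/(4n)$. On that interval $\sigma$ is comparable to $\sigma(t)$, which proves (ii).
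\end{proof}

\appendix

\section{Results quoted from the literature}\label{appA}

\begin{thm}\label{thm:known}
Let $-3\le\gamma<0$.
\begin{itemize}
\item[(1)] \textbf{Global solutions.} If $f_0\ge0$ is continuous and bounded by a Gaussian, then \eqref{eq:H} has a unique global classical solution. It is continuous up to $t=0$, and bounded by a Gaussian on each bounded time interval. For $t>0$ it is smooth, positive and in the Schwartz class. It conserves mass, momentum and energy. Its entropy and its Fisher information $\int|\na f|^2/f\dd v$ are finite for $t>0$ and nonincreasing.
\item[(2)] \textbf{Smoothing.} There exists $m=m(\gamma)$ such that any classical solution of \eqref{eq:H} with $\sup_{0\le t\le1}\|f(t)\|_{L^2_m}\le C$ satisfies $\|f(1)\|_{L^\infty}\le C'$, where $C'$ depends only on $C$ and $\gamma$.
\item[(3)] \textbf{Local maximum principle.} Let $\pa_su-A:\na^2u=S$ in $Q_1=(-1,0]\times B_1\subset\R^{1+3}$, where $u\in C^{1,2}$ and $\frac12I\le A\le2I$. Then
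\[
|u(0,0)|\le C\big(\|u\|_{L^4(Q_1)}+\|S\|_{L^4(Q_1)}\big),
\]
with an absolute constant $C$.
\end{itemize}
\end{thm}

Part (1) is \cite[Theorems 1.2, 2.1 and 2.3]{GS}. Part (2) is the case $p=2$ of \cite[Theorem 3.7]{Si}, as stated in \cite[Theorem 2.2]{GS}. For part (3), see \cite[Chapter VII]{Li}.

\section{Moments and entropy dissipation}\label{appB}

The two lemmas below are variants of results of Carrapatoso, Desvillettes and He \cite{CDH}, and the arguments are essentially theirs. We include them because the entropy estimate is written out there only for $\kappa=3$. Throughout, $f$ is the solution in Proposition \ref{prop:relax}, $t\ge1$, $f_*:=f(w)$ and $z:=v-w$. We put $\xi:=\na\log(f/\mu)$ and $Z:=z\times(\xi(v)-\xi(w))$, so that
\[
\cD=\frac12\iint|z|^{-\kappa}|Z|^2ff_*\dd v\dd w,\qquad \int_1^\infty\cD\dd t<\infty.
\]

\begin{lem}\label{lem:mom}
For every $m$, we have $M_m(t)\ls_mt$.
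\end{lem}

\begin{proof}
It suffices to treat $m\ge6$. Let $\varphi:=\br v^m$. With $\chi$ as in Lemma \ref{lem:U}, split $a=\chi(|z|)a+(1-\chi(|z|))a$. Accordingly, $M_m'=I_1+I_2$.

The symmetric weak formulation gives
\[
I_1=-\frac12\iint\chi\,a(z)\big(\xi(v)-\xi(w)\big)\cdot\big(\na\varphi(v)-\na\varphi(w)\big)ff_*.
\]
For $|z|\le2$ we have $|z|^{2-\kappa}|\na\varphi(v)-\na\varphi(w)|^2\ls\br v^{m-2}\br w^{m-2}$. By the Cauchy--Schwarz inequality,
\[
|I_1|\ls\cD^{1/2}M_{m-2}\ls\cD M_m+M_{m-4}.
\]

Let $\omega:=(1-\chi(|z|))|z|^{-\kappa}\ls\br z^{-\kappa}$. In $I_2$ we move both derivatives onto $\varphi$ and symmetrize the first term. This gives
\[
I_2=m\iint\omega\Big[-\big(\br v^{m-2}-\br w^{m-2}\big)\big(|v|^2-|w|^2\big)+(m-2)\br v^{m-4}|v\times w|^2\Big]ff_*.
\]
The first integrand is nonpositive. Restricting it to $|w|\le3$ and $|v|\ge6$, we bound its contribution by $-cM_{m-\kappa}+C$.

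For the second, use $|v\times w|\le|v||w|$ when $|w|\le|v|/2$, and $|v\times w|\le|v||z|$ otherwise. In both cases
\[
\omega\br v^{m-4}|v\times w|^2\ls\br w^2\br v^{m-2-\min(\kappa,2)}.
\]
Both $m-4$ and $m-2-\min(\kappa,2)$ are smaller than $m-\kappa$, so the corresponding moments are absorbed. We obtain $M_m'\le C\cD M_m+C$, and Gronwall's lemma concludes.
\end{proof}

\begin{lem}\label{lem:ent}
For every $\rho\ge1$, we have
\[
\cH\ls\rho^3M_7^2\,\cD+\int_{\br v\ge\rho}\big(f^{3/2}+\br v^2f+\mu\big)\dd v.
\]
\end{lem}

\begin{proof}
Choose axes in which $\int v\otimes v\,f\dd v=\operatorname{diag}(P_1,P_2,P_3)$. Then $P_1+P_2+P_3=3$. We also have $P_j\ge c>0$, since by \eqref{eq:L3} a thin slab in the ball $\{|v|\le3\}$ carries little mass. Integration by parts gives
\[
Z_0:=\int Zf_*\dd w=v\times\xi(v),\qquad
Z_j:=\int Zw_jf_*\dd w=-P_j\,e_j\times\xi(v)-(P_j-1)\,v\times e_j.
\]
Since $|z|^\kappa\br w^2\ls\br v^\kappa\br w^5$, the Cauchy--Schwarz inequality yields
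\[
\int\br v^{-\kappa}|Z_j|^2f\dd v\ls M_5\cD,\qquad j=0,1,2,3.
\]
Next, $P_2-P_1=\int v_1v_2\,(Z_0\cdot e_3)f\dd v$, and similarly for the other pairs. Hence $|P_j-1|^2\ls M_7M_5\cD$. As $\sum_j|e_j\times\xi|^2=2|\xi|^2$, we conclude that
\[
\int\br v^{-\kappa}|\xi|^2f\dd v\ls M_7^2\,\cD.
\]

The Hessian of $|v|^2/2+\kappa\log\br v$ is at least $(1-\kappa/8)I$. By the Bakry--\'Emery criterion \cite{BE}, the probability measure proportional to $\br v^{-\kappa}\mu$ satisfies a logarithmic Sobolev inequality. Let $\bar h$ be the mean of $h=f/\mu$ for this measure. It is bounded above and below, by the conservation of mass and energy. With $\Psi:=h\log(h/\bar h)-h+\bar h\ge0$, we get
\[
\int\br v^{-\kappa}\Psi\mu\dd v\ls M_7^2\,\cD.
\]
Finally, $\int\Psi\mu\dd v=\cH+\bar h-1-\log\bar h\ge\cH$, and $\Psi\mu\ls f^{3/2}+\br v^2f+\mu$. Splitting $\int\Psi\mu\dd v$ at $\br v=\rho$ proves the lemma.
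\end{proof}

\end{document}
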